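\documentclass[12pt]{article}
\parskip=\medskipamount
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\vp{\varphi}
\def\vt{\vartheta}
\def\Z{\mathbb Z}
\def\F{\mathbb F}
\def\E{\mathbb E\,}
\def\cR{\mathcal R}
\def\fm{\mathfrak m}
\def\leg#1#2{\Big(\frac{#1}{#2}\Big)}

\begin{document}
\title{Short character sums for almost all moduli\footnote{2020 {\it Mathematics Subject Classification}. 11L40, 11T24, 11G20.}
\footnote{{\it Key words}. character sums, Burgess' bound, Stepanov's method}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\bf Abstract}

\noindent We obtain nontrivial bounds for sums of real characters over arbitrary intervals well below Burgess' length $q^{1/4}$. With at most $O(Q^{1-\delta})$ exceptional moduli $q\le Q$, prime or composite, the sum over every interval of size $q^{\alpha}$, $\alpha>\frac16$, is smaller than the trivial bound by an explicit factor. The factor decreases from $1$ to $1/\sqrt3$ as $\alpha$ goes from $\frac16$ to $\frac14$. Polynomial phases are allowed, and small prime factors of $q$ extend the range further. The main tool is an essentially optimal third moment bound for patterns of Jacobi symbols, averaged over the modulus.

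\bigskip

\noindent{\bf Introduction.}

\noindent Let $\chi$ be a real primitive character modulo $q$, and let $I$ be an interval of size $N$, located anywhere. We ask how small $N$ may be if $\sum_{n\in I}\chi(n)$ is to have a nontrivial bound.

Burgess [Bu] proved cancellation for $N>q^{\frac14+\epsilon}$. For general moduli the exponent has not moved since; see [KPT] for the present state of the prime case. Much shorter sums can be treated when $q$ has only small prime factors. This goes back to Graham and Ringrose [GR]. Chang [C2] combined their method with Postnikov's and with her estimate for mixed sums [C1], under the condition that the prime factors of $q$ are below $N^{1/1000}$. Cochrane, Granville and Zheng [CGZ] allow prime factors up to $N^{1-\epsilon}$, and a single one up to $N^{2-\epsilon}$. When $N<q^{1/4}$, these conditions exclude most moduli.

For intervals starting at the origin, the question is governed by the zeros of $L(s,\chi)$. There the zero-free half-plane of [O] gives cancellation as soon as $N$ exceeds a power of $\log q$, and a proof of the Generalized Riemann Hypothesis has been announced [A]. Neither is known to improve Burgess' exponent for intervals in general position, and we use neither.

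Our result is uniform in the position of the interval and needs no assumption on the factorization of $q$. Denote
\be\label{theta}
\vt(\alpha)=\frac{1-2\alpha}{\sqrt{2\alpha(1+2\alpha)}}.
\ee
This function is decreasing, with $\vt(\frac16)=1$, $\vt(\frac15)=0.801\ldots$ and $\vt(\frac14)=1/\sqrt3$.

\noindent{\bf Theorem 7.} {\it Fix $\frac16<\alpha\le\frac14$, $\epsilon>0$ and $\ell\ge0$. There is $\delta>0$ such that all but $O(Q^{1-\delta})$ moduli $q\le Q$ have the following property. For every real primitive character $\chi$ modulo $q$, every interval $I$ of size $N\ge q^\alpha$, and every $F\in\mathbb R[x]$ of degree at most $\ell$,
\be\label{main}
\Big|\sum_{n\in I}\chi(n)e(F(n))\Big|\le\big(\vt(\alpha)+\epsilon\big)\,\frac{\phi(q)}q\,N.
\ee}

The trivial bound is $(1+o(1))\frac{\phi(q)}qN$. Since the exceptional set is small by a power, the theorem also applies to almost all primes, almost all products of two primes of equal size, and so on.

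Small prime factors help. Let $q_Y$ be the product of the primes $p|q$ with $p>Y$. In Theorem 7$'$ we prove \eqref{main}, for $Y\ge Q^\epsilon$ and $q_Y>1$, in the range
$$
N\ge Q^{\epsilon}\big(Y+\sqrt Y\,q_Y^{\,\alpha}\big).
$$
This goes below $q^{1/6}$ when $Y$ is small and $q/q_Y$ exceeds $Y^3$ by a power of $Q$.

The result falls short of what one wants in two respects. The saving in \eqref{main} is a constant factor, and we do not obtain $o(N)$. Also, we cannot remove the exceptional moduli.

The exponent $\frac14$ arises as follows. One biased interval of size $N$ produces about $N^2$ residues $a$ at which a very short sum $\sum_{b\in B}\chi(a+b)$ is biased. Weil's bound allows $\sqrt q$ such residues. We replace Weil's bound by a third moment estimate (Theorem 4). Let $\Omega$ be any set of sign patterns on $B$, and count the residues whose pattern lies in a random translate of $\Omega$. On average over the modulus, the upper tail of this count has the same third moment as for independent random patterns, up to logarithms. In effect, $\sqrt q$ becomes $q^{1/3}$.

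For prime moduli, this is proved by Stepanov's method (see [Bm]), with one auxiliary function over $\Z$ that serves all primes at once. In our range the usual non-vanishing argument is not available. Instead, we show that each vanishing modulo $p$ lowers the rank of a fixed matrix by $p$, because Frobenius is inseparable. The size of a minor then limits the number of such primes (Theorem 1). It is essential that $\Omega$ be arbitrary. This is what lets us apply the estimate to one prime factor after another and reach composite moduli. It also gives the constant \eqref{theta}.

Several ideas are borrowed. Auxiliary functions of small height on the square of a curve are familiar from Vojta's proof of Mordell's conjecture [V]. Comparing a polynomial with its derivative in order to exploit separability is the main step in Lewko's incidence theorem [L], which suggested our \S1. Stepanov-type arguments at or beyond the square root threshold, for two arbitrary sets in a prime field, are due to Hanson and Petridis [HP] and A. Cochrane [Co]. The shifts $n\mapsto n+vb$ are those of Burgess. Shifting by multiples of divisors of $q$ comes from [GR], although we replace the differencing by a count of patterns, which costs nothing in the constant. The phase $e(F(n))$ is removed by the subdivision argument of [C1], [C2]. The value $1/\sqrt3$ is the $L^2\to L^4$ threshold in Bonami's inequality [Bo].

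As a consequence of Theorem 7, there is $c>0$ such that for almost all $q$, every interval of size $q^{\frac14-c}$ has $\chi(n)=1$ on at least $21\%$ of its reduced residues, and $\chi(n)=-1$ on at least $21\%$ (Corollary 8). For almost all primes we also get a nontrivial bound for double sums over an interval and an arbitrary set of size $p^{\frac13+\epsilon}$, where Karatsuba's theorem [K] needs $p^{\frac12+\epsilon}$ (Corollary 9), and a bound for Fekete polynomials (Corollary 10).

Section 1 contains the rank argument and Section 2 the auxiliary function. The third moment is derived in Section 3. In Section 4 we convert it into a bound for correlations. Section 5 states the main theorem in its general form, Section 6 proves it, and Section 7 gives the applications.

\bigskip

\noindent{\bf Notations and Conventions.}

1. $e(\theta)=e^{2\pi i\theta}$, and $\big(\frac\cdot r\big)$ is the Jacobi symbol.

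2. $B$ is a set of $k\ge1$ integers in $[0,H]$, where $H\ge1$.

3. A prime $p$ is {\it good} if it is odd and the elements of $B$ are distinct modulo $p$.

4. $G=\{\pm1\}^B$, a group under coordinatewise multiplication. Its uniform probability measure is $\mu$, and $\mathbb E$ is the mean with respect to $\mu$.

5. For $S\subset B$ and $\tau\in G$, we write $\tau_S=\prod_{b\in S}\tau_b$ and $f_S(x)=\prod_{b\in S}(x+b)$. Also, $f=f_B$.

6. $p\sim P$ means that $p$ is a good prime in $(P,2P]$. Here $P$ is a power of $2$ and $2\le P\le R$.

7. $\mathcal S_s(R)$ is the set of square-free $r$, $1<r\le R$, with at most $s$ prime factors, all of them good.

8. $X\lesssim X'$ means $X\le(k\log 2HR)^{C}X'$, where $C$ depends at most on $s$.

9. In \S\S1--2, implied constants are absolute. In \S\S4--7, they may depend on the fixed parameters, and $R$ and $Q$ are sufficiently large.

\section{Frobenius relations.}

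The following theorem says that a fixed family of integer polynomials can give a linear relation among the $f_S^{(p+1)/2}$ only for few primes $p$.

\noindent{\bf Theorem 1.} {\it Let $D\ge k$, and let $A_S\in\Z[x]$ $(S\subset B)$ have degree at most $D$. Assume that their coefficients, taken together, are coprime and at most $e^h$ in absolute value. For a good prime $p$ and $\tau\in G$, put
$$
\Psi_{p,\tau}=\sum_{S\subset B}\tau_S\,A_S\,f_S^{(p+1)/2}\in\F_p[x],\qquad E_p=\{\tau\in G:\Psi_{p,\tau}=0\}.
$$
Then
\be\label{1.1}
\sum_{p\ \rm good}\mu(E_p)\,p\log p\ll D\,(h+k\log 2DH).
\ee}

\noindent{\it Proof.} We work in the ring
$$
\cR=\Z[x,\,y_b\ (b\in B)]\big/\big(y_b^2-x-b\big)_{b\in B}.
$$
It has the $\Z$-basis $x^jy_S$, where $y_S=\prod_{b\in S}y_b$. It carries the derivation $\partial=2f\frac d{dx}$, given by
$$
\partial x=2f,\qquad \partial y_b=y_b\,\frac f{x+b}.
$$

\noindent{\it Step 1. A linear map that counts distinct zeros.}

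Let $K$ be a field whose characteristic is zero or a good prime. Put $\cR_K=\cR\otimes K$ and extend $\partial$ linearly over $K$. The functions $x+b$ are independent modulo squares, and no two vanish together. Hence $\cR_K$ is the coordinate ring of a smooth, geometrically irreducible affine curve. It is a tame cover of the line with group $G$, and Hurwitz' formula gives $2g-2<2^kk$ for its genus.

Let $U(n)$ be the space of $v\in\cR_K$ such that $v/x^n$ is regular at infinity. It is stable under $G$, so it has the basis $x^jy_S$ with $j+\frac12|S|\le n$. In particular, its dimension does not depend on $K$. Take $n=D+2k$. For $0\ne\vp\in\cR_K$, consider
$$
M_\vp:U(n+k)\oplus U(n)\to\cR_K,\qquad (u,v)\mapsto u\vp+v\,\partial\vp .
$$
At the places at infinity, $dx/x$ has simple poles and $d\vp/\vp$ has at most simple poles. So $x^{-k}\partial\vp/\vp$ is regular there, and
\be\label{1.2}
\ker M_\vp\simeq U(n)\cap\mathfrak a,\quad\text{where }\ \mathfrak a=\{v\in\cR_K:v\,\partial\vp/\vp\in\cR_K\}.
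\ee

Let $\fm$ be a maximal ideal of $\cR_K$ with local parameter $\pi$, and let $\vp$ have order $\nu$ at $\fm$. Then $\partial\vp/\vp-\nu\,\partial\pi/\pi$ is regular at $\fm$. Therefore
\be\label{1.3}
\mathfrak a\ \text{ is the product of those $\fm$ for which }\ \nu\ne0\text{ in }K\ \text{ and }\ \partial\fm\not\subset\fm .
\ee
If $f\in\fm$, then some $y_b\in\fm$, and $\partial\cR_K\subset\fm$. Thus only the ideals counted in
$$
Z(\vp)=\sum_{\vp\in\fm,\ f\notin\fm}[\cR_K/\fm:K]
$$
can occur in \eqref{1.3}. In characteristic zero all of them occur. Indeed, such an $\fm$ contains an irreducible polynomial $\psi(x)$, and $\partial\psi=2f\psi'\notin\fm$.

\noindent{\it Step 2. Characteristic zero.}

Let $\cR'$ be a second copy of $\cR$, in variables $x',y_b'$, and put
$$
\Phi=\sum_{S\subset B}A_S(x)\,y_S\,y_S'\in\cR\otimes\cR'.
$$
Let $K_0$ be the fraction field of $\cR'$. For good $p$, let $K_p$ be the fraction field of the domain $\cR'/p\cR'$. The images of $\Phi$ in $\cR_{K_0}$ and $\cR_{K_p}$ are nonzero, since the coefficients are coprime. Denote by $M_0,M_p$ and $Z_0,Z_p$ the corresponding maps and numbers from Step 1.

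Since $\Phi\in U(D+k)$, we have $Z_0\le2^k(D+k)$. Hence $2^kn-Z_0>2g-2$. By \eqref{1.2} and the Riemann--Roch theorem,
\be\label{1.4}
\dim\ker M_0=\dim U(n)-Z_0.
\ee

\noindent{\it Claim.} $Z_p\le Z_0$.

\noindent{\it Proof of Claim.} Let $\mathcal O$ be the localization of $\cR'$ at $p\cR'$. It is a discrete valuation ring with uniformizer $p$ and residue field $K_p$. In the domain $\mathcal A=(\cR\otimes\mathcal O)[1/f]$, the ideal $p\mathcal A$ is prime and does not contain $\Phi$. The minimal primes over $\Phi$ have height one, so none of them contains $p$. Therefore $\mathcal B=\mathcal A/\sqrt{\Phi\mathcal A}$ is a torsion-free $\mathcal O$-module. Its rank is $Z_0$, and so $\dim_{K_p}\mathcal B/p\mathcal B\le Z_0$. Finally, $\mathcal B/p\mathcal B$ maps onto the product of the residue fields counted in $Z_p$. $\quad\square$

\noindent{\it Step 3. Characteristic $p$.}

Let $\mathcal F$ be the fraction field of $\cR/p\cR$. Given $\tau\in G$, the substitution
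$$
x'\mapsto x^p,\qquad y_b'\mapsto\tau_b\,y_b^p
$$
identifies $K_p$ with $\mathcal F^p$. Since $\mathcal F=\mathcal F^p[x]$ has degree $p$ over $\mathcal F^p$, we get a surjection $\cR_{K_p}\to\mathcal F$ whose kernel $\fm_\tau$ is a maximal ideal of degree $p$. These ideals are distinct, as $\fm_\tau$ contains each $y_b'-\tau_by_b^p$, and they do not contain $f$.

The surjection commutes with $\partial$, because $\partial$ annihilates $\mathcal F^p$. Hence $\partial\fm_\tau\subset\fm_\tau$. It also sends $\Phi$ to $\Psi_{p,\tau}$. So for $\tau\in E_p$, the ideal $\fm_\tau$ contributes $p$ to $Z_p$ but does not occur in \eqref{1.3}. By \eqref{1.2}, \eqref{1.4} and the claim,
\be\label{1.5}
\dim\ker M_p\ge\dim U(n)-Z_p+p|E_p|\ge\dim\ker M_0+p|E_p|.
\ee

\noindent{\it Step 4. The size of a minor.}

In the bases $x^jy_S$, the matrix of $M_0$ has entries in $\cR'$, and $M_p$ is its reduction modulo $p$. Let $\Theta\in\cR'$ be a nonzero minor whose order is the rank of $M_0$. By \eqref{1.5} and the Smith normal form over $\mathcal O$, it is divisible by $p^{p|E_p|}$ in $\mathcal O$, hence in $\cR'$. This holds for all good $p$.

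On $\cR\otimes\cR'$ use the norm
$$
\Big\|\sum c_{j,S,j',S'}\,x^jy_S\,x'^{j'}y'_{S'}\Big\|=\sum|c_{j,S,j',S'}|\sqrt{f_S(1)f_{S'}(1)}.
$$
It is submultiplicative and bounds every coefficient. We have
$$
\|\Phi\|\le2^k(D+1)e^h(H+1)^k,\qquad\|\partial\Phi\|\le(2D+k)(H+1)^k\|\Phi\|.
$$
Thus the norms of the entries in any column add up to at most $\exp O(h+k\log2DH)$. There are $O(2^kD)$ columns. Therefore
$$
\sum_p p|E_p|\log p\le\log\|\Theta\|\ll2^kD\,(h+k\log2DH),
$$
which is \eqref{1.1}. $\quad\square$

\section{Stepanov's method over the integers.}

Let $r$ be odd and square-free. If $(f(a),r)=1$, the {\it pattern} of $a$ is
$$
\sigma_r(a)=\bigg(\leg{a+b}r\bigg)_{b\in B}\in G.
$$
For a function $w$ on $G$, define
$$
T_rw(\tau)=\sum_{\substack{a\bmod r\\ (f(a),r)=1}}w\big(\tau\,\sigma_r(a)\big).
$$
Thus $T_r1_\Omega(\tau)$ is the number of residues whose pattern lies in $\tau\Omega$. The Chinese Remainder Theorem gives $T_{rr'}=T_rT_{r'}$ for $(r,r')=1$. For $w\ge0$ we have $\E T_rw\le r\,\E w$ and $\max T_rw\le r\max w$.

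\noindent{\bf Proposition 2.} {\it Let $1\le m\le P$ be an integer, and let $\Omega\subset G$ satisfy $\mu(\Omega)\le\frac1{4m}$. Then
\be\label{2.1}
\sum_{p\sim P}\mu\Big\{T_p1_\Omega\ge\frac{3kP}m\Big\}\lesssim\frac{m^2}P.
\ee}

\noindent{\it Proof.} The coefficient of $u^j$ in $(1+4u)^{1/2}$ is an integer of size at most $4^j$. Hence
$$
W_S(x,z)=f_S(x)\prod_{b\in S}\Big(1+4z\,\frac{f(x)}{x+b}\Big)^{1/2}
$$
lies in $\Z[x][[z]]$. For $j<m$, its coefficient of $z^j$ is a polynomial of degree at most $km$, with coefficients bounded by $\big(4k(H+1)^k\big)^m$.

Take $D=km$. We look for $A_S\in\Z[x]$ of degree less than $D$ such that
\be\label{2.2}
\sum_{S\subset B}\sigma_S\,A_S(x)\,W_S(x,z)\equiv0\pmod{z^m}\qquad\text{for all }\sigma\in\Omega.
\ee
There are $2^kD$ unknowns and at most $2Dm|\Omega|\le\frac12\,2^kD$ linear equations. By Siegel's lemma ([HS], Lemma D.4.1), there is a nonzero integer solution bounded by $2^kD\big(4k(H+1)^k\big)^m$. Dividing by a common factor, we are in the situation of Theorem 1, with $h\ll mk\log2H$.

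Let $p\sim P$, and let $a\in\F_p$ with $f(a)\ne0$. In $\F_p[[x-a]]$ put $z=(x^p-x)/(4f(x))$, which vanishes at $a$. The series $(x+b)^{(p-1)/2}$ has constant term $\big(\frac{a+b}p\big)$, and its square is
$$
\frac{x^p+b}{x+b}=1+4z\,\frac{f(x)}{x+b}.
$$
Therefore $f_S^{(p+1)/2}=\sigma_p(a)_S\,W_S(x,z)$. By \eqref{2.2}, $\Psi_{p,\tau}$ vanishes to order at least $m$ at $a$ whenever $\tau\sigma_p(a)\in\Omega$.

On the other hand, $\deg\Psi_{p,\tau}<km+kp\le3kP$. So $T_p1_\Omega(\tau)\ge3kP/m$ forces $\tau\in E_p$. Now \eqref{2.1} follows from \eqref{1.1}. $\quad\square$

\section{A third moment for composite moduli.}

We first remove the relation between the density of $\Omega$ and the level, and pass from sets to weights.

\noindent{\bf Lemma 3.} {\it {\rm(i).} Let $\Omega\subset G$ have density $\rho>0$, and let $t\ge24k\rho P$. Then
\be\label{3.1}
\sum_{p\sim P}\mu\{T_p1_\Omega\ge t\}\lesssim\frac{\rho P^2}{t^3}.
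\ee

{\rm(ii).} Let $w$ be an integer-valued function on $G$ with $0\le w\le2^sR$. Then there are integer-valued functions $w_p\ge0$, for $p\sim P$, such that
\be\label{3.2}
0\le T_pw-w_p\le24kP\,\E w\qquad\text{and}\qquad\sum_{p\sim P}\E w_p^3\lesssim P^2\,\E w^3.
\ee}

\noindent{\it Proof.} (i). Let $X_p=\{T_p1_\Omega\ge t\}$. Markov's inequality gives $\mu(X_p)\le2\rho P/t$, which suffices if $t\le3k$. If $t>2P$, then $X_p$ is empty. In the remaining range put
$$
m=\Big\lceil\frac{3kP}t\Big\rceil,\qquad u=\Big\lfloor\frac1{4m\rho}\Big\rfloor.
$$
Then $m\le\min(P,6kP/t)$, $u\ge1$, and $u\,\mu(X_p)\le1$.

Choose $g_1,\dots,g_u\in G$ independently and uniformly, and let $\Omega^*=\bigcup g_i\Omega$. Its density is at most $\frac1{4m}$, and $T_p1_{\Omega^*}\ge t\ge3kP/m$ on $\bigcup g_iX_p$. The expected measure of this last union is
$$
1-\big(1-\mu(X_p)\big)^u\ge\tfrac12\,u\,\mu(X_p).
$$
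Applying Proposition 2 to $\Omega^*$ and averaging over the $g_i$, we get
$$
\sum_{p\sim P}\mu(X_p)\lesssim\frac{m^2}{uP}\lesssim\frac{\rho m^3}P\lesssim\frac{\rho P^2}{t^3}.
$$

(ii). Expand $w=\sum_j2^j1_{\Omega_j}$ in binary digits. There are $O(s+\log R)$ terms. Let $v_{j,p}$ be equal to $T_p1_{\Omega_j}$ where this is at least $24k\mu(\Omega_j)P$, and zero elsewhere. Its nonzero values lie in $[1,2P]$. Summing \eqref{3.1} over dyadic levels gives
$$
\sum_{p\sim P}\E v_{j,p}^3\lesssim\mu(\Omega_j)P^2.
$$
Put $w_p=\sum_j2^jv_{j,p}$. The first part of \eqref{3.2} is clear. The second follows from H\"older's inequality, since $\sum_j2^{3j}\mu(\Omega_j)\le\E w^3$. $\quad\square$

\noindent{\bf Theorem 4.} {\it For every $\Omega\subset G$,
\be\label{3.3}
\sum_{r\in\mathcal S_s(R)}\E\big(T_r1_\Omega-24ks\,r\,\mu(\Omega)\big)_+^3\lesssim R^2\mu(\Omega).
\ee}

\noindent{\it Proof.} It suffices to treat $r=p_1\cdots p_\nu$ with $p_i\sim P_i$, for fixed $\nu\le s$ and fixed $P_i$ with $P_1\cdots P_\nu\le R$.

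Start from $w=1_\Omega$. Lemma 3(ii) gives functions $w_{p_1}$. For each $p_1$, apply the lemma to $w_{p_1}$ to get functions $w_{p_1,p_2}$, and continue in this way. We claim that for $j\le\nu$,
\be\label{3.4}
0\le T_{p_j}\cdots T_{p_1}1_\Omega-w_{p_1,\dots,p_j}\le24kj\,p_1\cdots p_j\,\mu(\Omega),
\ee
\be\label{3.5}
\sum_{p_1,\dots,p_j}\E w_{p_1,\dots,p_j}^3\lesssim(P_1\cdots P_j)^2\mu(\Omega).
\ee
Assume this for some $j<\nu$. The left inequality in \eqref{3.4} shows that $w_{p_1,\dots,p_j}$ is at most $2^sR$ and has mean at most $p_1\cdots p_j\,\mu(\Omega)$. So the lemma applies. Acting by $T_{p_{j+1}}$ on \eqref{3.4} and adding the first part of \eqref{3.2}, we get \eqref{3.4} for $j+1$. The second part of \eqref{3.2} gives \eqref{3.5} for $j+1$.

The case $j=\nu$ proves the theorem. $\quad\square$

\noindent{\it Remark 3.1.} The bound \eqref{3.3} is sharp up to the implied factor. Let $\Omega$ be a single point and $B=[1,k]$ with $k=\lceil3\log R\rceil$. Then each prime $r\in(R/2,R]$ contributes $\gg R\,\mu(\Omega)$.

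\section{Correlation with a fixed sequence.}

Fix $\frac16<\alpha\le\frac14$ and write $\vt=\vt(\alpha)$. Define $\beta,\gamma,\kappa>0$ by
$$
\beta^2=\frac{1+2\alpha}{1+6\alpha},\qquad\gamma^2=\frac{8\alpha}{1+6\alpha},\qquad
\kappa=\frac{\beta^2-2\vt\beta\gamma+\gamma^2}{1-\vt^2}.
$$
Since $\vt\beta\gamma=\frac{2(1-2\alpha)}{1+6\alpha}$ and $1-\vt^2=\frac{6\alpha-1}{2\alpha(1+2\alpha)}$, we find $\kappa=\frac{6\alpha(1+2\alpha)}{1+6\alpha}$. Hence
\be\label{4.1}
1-\beta^2-\gamma^2=\tfrac13\big(1-\beta^2-2\gamma^2\big)=2\alpha-\kappa.
\ee

We will apply Theorem 4 to a Hamming ball. Put $\eta=\sqrt{2(\log R)/k}$. For $c\in\mathbb R^B$ with $\sum c_b^2=k$, let
$$
\Omega=\Big\{\tau:\sum_b\tau_b\ge\beta\eta k\Big\},\qquad\Omega_c=\Big\{\tau:\sum_bc_b\tau_b\ge\gamma\eta k\Big\}.
$$
By Hoeffding's inequality,
\be\label{4.2}
\mu(\Omega)\le R^{-\beta^2},\qquad\mu(\Omega_c)\le R^{-\gamma^2}.
\ee
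The next lemma is a standard change of measure.

\noindent{\bf Lemma 5.} {\it For each $\epsilon>0$ there is $C_0=C_0(\alpha,\epsilon)$ with the following property. Assume $R\ge C_0$, $k\ge C_0\log R$, $\sum c_b^2=k$ and $|c_b|\le2$. If $\sigma\in G$ satisfies $\sum c_b\sigma_b\ge\vt k$, then
$$
\mu(\Omega_c\cap\sigma\Omega)\ge R^{-\kappa-\epsilon}.
$$}

\noindent{\it Proof.} Let $\theta=\frac1k\sum c_b\sigma_b\in[\vt,1]$. Choose $\xi,\zeta\ge0$ maximizing
$$
2(\beta\xi+\gamma\zeta)-(\xi^2+2\theta\xi\zeta+\zeta^2).
$$
At the maximum the partial derivatives are nonpositive, and the value equals $\xi^2+2\theta\xi\zeta+\zeta^2$. If we replace $\theta$ by $\vt$ and drop the sign conditions, the maximum can only increase, and it becomes $\kappa$. Therefore
\be\label{4.3}
\xi+\theta\zeta\ge\beta,\qquad\theta\xi+\zeta\ge\gamma,\qquad\xi^2+2\theta\xi\zeta+\zeta^2\le\kappa<1.
\ee

Let $\epsilon_1>0$ be small, and put $z_b=(1+\epsilon_1)\eta(\xi\sigma_b+\zeta c_b)=O(\eta)$. Let $\mu^*$ be the probability measure with density $\prod_b(1+z_b\tau_b)$ with respect to $\mu$. Under $\mu^*$ the $\tau_b$ are independent, with means $z_b$.

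By \eqref{4.3}, the sums $\sum\sigma_b\tau_b$ and $\sum c_b\tau_b$ have $\mu^*$-means at least $(1+\epsilon_1)\beta\eta k$ and $(1+\epsilon_1)\gamma\eta k$. Their variances are at most $k$. The logarithm of the density has variance $O(\log R)$ and mean
$$
\big(\tfrac12+O(\eta)\big)\sum z_b^2\le\big(\kappa+O(\epsilon_1+\eta)\big)\log R.
$$
Recall that $\eta^2k=2\log R$. Take $\epsilon_1$ small and then $C_0$ large. By Chebyshev's inequality, with $\mu^*$-probability at least $\frac12$ the point $\tau$ lies in $\Omega_c\cap\sigma\Omega$ and the density at $\tau$ is at most $\frac12R^{\kappa+\epsilon}$. The lemma follows. $\quad\square$

\noindent{\bf Theorem 6.} {\it Fix $\frac16<\alpha\le\frac14$, $\epsilon>0$ and $s,C_1\ge1$. Assume $H\le R^{C_1}$ and
$$
C_0\log R\le k\le(\log R)^{C_1},
$$
where $C_0$ is large in terms of $\alpha$ and $\epsilon$. Then all but $R^{1-\epsilon/3}$ moduli $r\in\mathcal S_s(R)$ have the following property. For every $c\in[-1,1]^B$, at most $R^{2\alpha+\epsilon}$ residues $a$ modulo $r$ satisfy
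\be\label{4.4}
(f(a),r)=1\qquad\text{and}\qquad\sum_{b\in B}c_b\leg{a+b}r\ge\vt(\alpha)\,k.
\ee}

\noindent{\it Proof.} The factors implied by $\lesssim$ are now $R^{o(1)}$. By Theorem 4, all but $R^{1-\epsilon/3}$ moduli $r\in\mathcal S_s(R)$ satisfy
\be\label{4.5}
\E\big(T_r1_\Omega-24ksR\,\mu(\Omega)\big)_+^3\le R^{1+\epsilon/2}\mu(\Omega).
\ee
This condition does not involve $c$. Fix such an $r$, and let $\mathcal X$ be the set of solutions of \eqref{4.4}. We may assume it is nonempty. Then $\vt^2k\le\sum c_b^2\le k$. Multiplying $c$ by a factor in $[1,\sqrt3]$, we arrange that $\sum c_b^2=k$ and $|c_b|\le2$, while \eqref{4.4} still holds on $\mathcal X$.

Apply Lemma 5, with $\epsilon/4$, to $\sigma=\sigma_r(a)$ for each $a\in\mathcal X$. Then use \eqref{4.5} and H\"older's inequality. This gives
$$
\begin{aligned}
|\mathcal X|\,R^{-\kappa-\epsilon/4}&\le\E\big(1_{\Omega_c}\,T_r1_\Omega\big)\\
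&\le24ksR\,\mu(\Omega)\mu(\Omega_c)+\mu(\Omega_c)^{2/3}\big(R^{1+\epsilon/2}\mu(\Omega)\big)^{1/3}.
\end{aligned}
$$
By \eqref{4.1} and \eqref{4.2}, each of the last two terms is at most $R^{2\alpha-\kappa+\epsilon/6}$. $\quad\square$

\section{The main theorem.}

Recall that $q_Y$ is the product of the primes $p|q$ with $p>Y$. The general form of our result is the following.

\noindent{\bf Theorem 7$'$.} {\it Fix $\frac16<\alpha\le\frac14$, $0<\epsilon<1$ and $\ell\ge0$. All but $O(Q^{1-\epsilon^2/13})$ moduli $q\le Q$ have the following property. Assume $Y\ge Q^\epsilon$, $q_Y>1$ and
\be\label{5.1}
N\ge Q^\epsilon\big(Y+\sqrt Y\,q_Y^{\,\alpha}\big).
\ee
Then \eqref{main} holds for every real primitive $\chi$ modulo $q$, every interval $I$ of size $N$, and every $F\in\mathbb R[x]$ of degree at most $\ell$.}

The moduli with $q_Y=1$ are covered by the following special case of [C2], Theorem 8.

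\noindent{\bf Chang's Theorem.} {\it Fix $\alpha>0$ and $\ell\ge0$. Let $\chi$ be a real primitive character to a large modulus $q$. Assume $q^\alpha\le N<q$, and $p^{1000}<N$ for all $p|q$. Then for $|I|=N$ and real $F$ of degree at most $\ell$,
$$
\sum_{n\in I}\chi(n)e(F(n))\ll Ne^{-\sqrt{\log N}}.
$$}

\noindent{\it Proof of Theorem 7.} We may assume $Q/2<q\le Q$. Subdividing $I$, we may also assume $N\le3q^\alpha$. Choose $\frac16<\alpha'<\alpha$ with $\vt(\alpha')\le\vt(\alpha)+\frac\epsilon2$. Then choose $0<\epsilon'\le\frac\epsilon2$ with $\alpha'+2\epsilon'<\alpha$ and $2000\epsilon'<\alpha$, and take $Y=Q^{\epsilon'}$.

If $q_Y>1$, Theorem 7$'$ applies with $\alpha'$ and $\epsilon'$. If $q_Y=1$, Chang's Theorem applies. Its bound is stronger than \eqref{main}, since $q/\phi(q)\ll\log\log q$. $\quad\square$

\section{The proof of Theorem 7$'$.}

Write $q=dr$ with $r=q_Y$. A real primitive character has a conductor which is square-free apart from a factor $4$ or $8$. Thus
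$$
\chi(n)=\chi_d(n)\leg nr,
$$
where $\chi_d$ is a real primitive character modulo $d$. The modulus $r$ is odd and square-free. It has at most $s=\lfloor1/\epsilon\rfloor$ prime factors, all larger than $Q^\epsilon$.

\noindent{\it Step 1. The set of shifts.}

We construct a set $B$, depending only on $d$, $Q$ and $\epsilon$, on which $\chi_d$ has few patterns.

Let $d_0$ be the product of the primes $p|d$ with $p\le\log Q/\sqrt{\log\log Q}$. Since $q$ has $O(\log Q/\log\log Q)$ prime factors,
\be\label{6.1}
d_0=Q^{o(1)}\qquad\text{and}\qquad\frac{\phi(d_0)}{d_0}=(1+o(1))\frac{\phi(q)}q.
\ee

Let $Y_0\le Y$ be the maximum of $Q^\epsilon$ and the prime factors of $d$. Start from the prime power factorization of $d$, and merge two factors as long as their product is at most $Y_0$. At the end, at most one factor is below $Q^{\epsilon/2}$. Allowing factors equal to $1$, we obtain
$$
d=d_1\cdots d_J,\qquad d_j\le Y_0,\qquad J=\lceil2/\epsilon\rceil+1,
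$$
with the $d_j$ pairwise coprime. Accordingly, $\chi_d=\chi_{d_1}\cdots\chi_{d_J}$. Take
$$
L=\big\lceil(\log Q)^{1/(J-\frac12)}\big\rceil,\qquad k=L^J.
$$
The point of this choice is that
\be\label{6.2}
L^{J-1}=o(\log Q)\qquad\text{and}\qquad k/\log Q\to\infty.
\ee
Define
$$
B=\{g_1i_1+\dots+g_Ji_J:\ 0\le i_j<L\},
$$
where $g_j$ is a positive multiple of $d_0d_j$, and the $k$ sums are distinct. If the $g_j$ are chosen one after another, distinctness excludes fewer than $k^2$ values at each stage. So we may take $g_j\le k^2d_0d_j$, and then $B\subset[0,H]$ with $H=k^4d_0Y_0\le Q^2$.

\noindent{\it Step 2. The exceptional moduli.}

Fix $d$. Only $(\log Q)^{O(1)}$ primes fail to be good for $B$. We discard the $r\le Q/d$ that are divisible by such a prime exceeding $Q^\epsilon$. There are at most $Q^{1-\epsilon+o(1)}/d$ of them.

Next, for each power of two $R\in[Q^\epsilon,2Q/d]$, apply Theorem 6 with $\epsilon/4$ in place of $\epsilon$. Its assumptions hold by \eqref{6.2}. We discard the exceptional $r$, of which there are at most $R^{1-\epsilon/12}\ll Q^{1-\epsilon^2/12}/d$.

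Summing over $R$ and $d$, we have discarded $O(Q^{1-\epsilon^2/13})$ products $q=dr$. For any other $q$, and for every $c\in[-1,1]^B$,
\be\label{6.3}
\text{\eqref{4.4} has }\ O\big(r^{2\alpha}Q^{\epsilon/4}\big)\ \text{ solutions }a.
\ee

\noindent{\it Step 3. From one interval to many residues.}

Suppose that \eqref{main} fails for such a $q$. Subdividing $I$, we may assume $N\le Q^3$, with \eqref{5.1} still valid. Adding a constant to $F$, we may assume that the sum $\Sigma$ in \eqref{main} is real and positive. Put
$$
V=\Big\lfloor\frac N{k^5d_0Y}\Big\rfloor,\qquad\mathcal V=\{1\le v\le V:(v,r)=1\},\qquad I^*=\{n\in I:(n,d_0)=1\}.
$$
By \eqref{5.1} and \eqref{6.1}, we have $V\ge1$ and
\be\label{6.4}
|\mathcal V|\ge\frac V2,\qquad|I^*|=(1+o(1))\frac{\phi(q)}qN,\qquad NV\ge r^{2\alpha}Q^{\epsilon}.
\ee

For $v\in\mathcal V$ and $b\in B$, the shift $vb$ is a multiple of $d_0$ and is at most $N/k$. Therefore
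$$
\Sigma=\frac1{k|\mathcal V|}\sum_{n\in I^*}\sum_{v\in\mathcal V}\sum_{b\in B}\chi(n+vb)\,e(F(n+vb))+O\Big(\frac Nk\Big),
$$
and the error term is $o(|I^*|)$. Let $v\bar v\equiv1\pmod r$. The real part of the sum over $b$ is
\be\label{6.5}
\sum_{b\in B}c_b(n,v)\leg{n\bar v+b}r,
\ee
where
$$
c_b(n,v)=\leg vr\chi_d(n+vb)\cos\big(2\pi F(n+vb)\big).
$$
The quantity \eqref{6.5} is at most $k$, and its mean over $I^*\times\mathcal V$ is at least $(\vt+\frac\epsilon2)k$. So it is at least $(\vt+\frac\epsilon4)k$ for a proportion at least $\frac\epsilon4$ of the pairs $(n,v)$. Among these we omit the pairs with $(f(n\bar v),r)>1$. Their number is at most $ksV(NQ^{-\epsilon}+1)$, which is negligible. At least $NVQ^{-o(1)}$ pairs remain.

\noindent{\it Claim. There is a set of $Q^{o(1)}$ vectors in $[-1,1]^B$ such that each $c(n,v)$ is within $\frac\epsilon4$ of one of them in every coordinate.}

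\noindent{\it Proof of Claim.} Write $b=\sum g_ji_j$. Since $d_j|g_j$, the value $\chi_{d_j}(n+vb)\in\{0,\pm1\}$ does not depend on $i_j$. So there are at most $2\cdot3^{JL^{J-1}}$ possibilities for the vector $\big((\frac vr)\chi_d(n+vb)\big)_b$. This is $Q^{o(1)}$ by \eqref{6.2}.

Also, $F(n+vb)$ is a polynomial in $i_1,\dots,i_J$ of degree at most $\ell$. Round its $O(1)$ coefficients modulo $1$ to multiples of $k^{-\ell-1}$. This changes its values modulo $1$ by $O(1/k)$, and leaves $k^{O(1)}$ possibilities. $\quad\square$

By the claim, there is a single $c\in[-1,1]^B$ such that $a=n\bar v$ satisfies \eqref{4.4} for at least $NVQ^{-o(1)}$ pairs $(n,v)$.

\noindent{\it Step 4. The residues are mostly distinct.}

We count the solutions of $nv'\equiv n'v\pmod r$ with $n,n'\in I$ and $v,v'\in\mathcal V$. Fix $v'\le v$ and let $g=(v,v')$. The integer $(nv'-n'v)/g$ is a multiple of $r$ in an interval of length $2Nv/g$. Each of its values is taken by at most $2Ng/v$ pairs $(n,n')$. Hence the number of solutions is
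$$
\ll\sum_{v'\le v\le V}\Big(1+\frac{Nv}{gr}\Big)\frac{Ng}v\ll NV\log Q+\frac{(NV)^2}r.
$$
By the Cauchy--Schwarz inequality, the pairs found in Step 3 give at least
$$
Q^{-o(1)}\min(NV,r)\ge r^{2\alpha}Q^{\epsilon/2-o(1)}
$$
distinct solutions of \eqref{4.4}. Here we used \eqref{6.4} and $r^{1-2\alpha}\ge r^{1/2}\ge Q^{\epsilon/2}$. This contradicts \eqref{6.3}, and the theorem is proved. $\quad\square$

\section{Applications.}

In this section, {\it almost all} means with $O(Q^{1-\delta})$ exceptions up to $Q$, for some $\delta>0$. The numbers $\frac16<\alpha\le\frac14$ and $\epsilon>0$ are fixed.

An interval of size $N\ge q^\alpha$ contains $\frac{\phi(q)}qN+O(q^{o(1)})$ integers coprime to $q$. So Theorem 7 with $F=0$ gives the following.

\noindent{\bf Corollary 8.} {\it For almost all $q$, every real primitive character modulo $q$ takes each of the values $1$ and $-1$ at least
$$
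\Big(\frac{1-\vt(\alpha)}2-\epsilon\Big)\frac{\phi(q)}qN
$$
times on every interval of size $N\ge q^\alpha$.}

The proportion $\frac12(1-\vt(\alpha))$ exceeds $0.099$ at $\alpha=\frac15$, and tends to $0.2113\ldots$ as $\alpha\to\frac14$.

Next we consider double sums.

\noindent{\bf Corollary 9.} {\it For almost all primes $p$, the following holds. If $\mathcal X\subset\F_p$ has at least $p^{2\alpha+\epsilon}$ elements and $I$ is an interval of size at least $(\log p)^2$, then
$$
\sum_{a\in\mathcal X}\Big|\sum_{b\in I}\leg{a+b}p\Big|\le\big(\vt(\alpha)+\epsilon\big)|\mathcal X||I|.
$$}

\noindent{\it Proof.} Let $R/2<p\le R$. Apply Theorem 6 with $\epsilon/2$ in place of $\epsilon$, $s=1$, $B=[1,k]$, $k=\lceil(\log R)^{3/2}\rceil$ and $c=\pm(1,\dots,1)$. Cut $I$ into translates of $B$ and a remainder of size $o(|I|)$. On each translate, the sum over $b$ is at most $\vt(\alpha)k$ in absolute value, except for at most $2R^{2\alpha+\epsilon/2}+k=o(|\mathcal X|)$ values of $a$. $\quad\square$

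Finally, we bound the Fekete polynomial on the unit circle. Unlike the sums in the P\'olya--Vinogradov inequality, it depends on short intervals in every position. Burgess' theorem gives the constant $\frac1{2\pi}+o(1)=0.159\ldots$ in the next estimate.

\noindent{\bf Corollary 10.} {\it For almost all primes $p$,
$$
\max_{\theta}\Big|\sum_{n=1}^{p-1}\leg np e(n\theta)\Big|\le0.147\,\sqrt p\,\log p.
$$}

\noindent{\it Proof.} Let $M$ be an integer nearest to $-p\theta$. Expand the Legendre symbol in additive characters and sum the geometric series. The sum is then bounded by
$$
\frac{\sqrt p}\pi\,\Big|\sum_{0<|j|<p/2}\frac1j\leg{M+j}p\Big|+O(\sqrt p).
$$
We sum by parts over positive and negative $j$. Use the trivial bound for $|j|\le p^{\frac16+\epsilon}$ and Burgess' bound for $|j|\ge p^{\frac14+\epsilon}$. In between, use Theorem 7 for finitely many values of $\alpha$, spaced $\epsilon$ apart. The coefficient of $\sqrt p\log p$ is then
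$$
\frac2\pi\Big(\frac16+\int_{1/6}^{1/4}\vt(\alpha)\,d\alpha\Big)+O(\epsilon)=0.1468\ldots+O(\epsilon).\quad\square
$$

\end{document}
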